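\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{n-1}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Dist}{Dist}
\DeclareMathOperator{\dv}{div}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{construction}{Construction}
\newtheorem{remark}{Remark}

\begin{document}
\title{Which Riemannian manifolds embed in $L^1$?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A metric embeds isometrically in $L^1$ when the distance between two points is the measure of the cuts that separate them. Crofton's formula gives such a representation for Euclidean spaces, round spheres, real hyperbolic spaces, and simply connected surfaces without conjugate points. We prove that no other complete Riemannian manifold has one. The classification rests on a sharp local estimate. In dimension at least three, a ball of small radius $r$ has $L^1$ distortion $1+\Theta(\omega^2r^4)+o(r^4)$, where $\omega$ is the difference between the largest and smallest sectional curvatures at its center. An explicit embedding attains this order. We extend the isometric result to reversible Finsler metrics in dimension at least three: such a metric embeds locally in $L^1$ if and only if its tangent norms do and its geodesics are straight lines in suitable coordinates.
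\end{abstract}

\section{Introduction and related work}\label{sec:intro}

Many constructions ask that a distance be a superposition of cuts, which is the same as asking for an isometric embedding in $L^1$ \cite{DL}. In geometric group theory, this is the structure of a space with measured walls \cite{CDH}. In computer science, it underlies similarity preserving hashing \cite{Ch}. In probability, it gives the white noise construction of L\'evy's Brownian field \cite{MC}.

For geodesic distances, the known examples come from integral geometry. In Euclidean, spherical, and hyperbolic space, distance is the measure of the separating hyperplanes \cite{Sa,Ro}. On a complete, simply connected surface without conjugate points, it is the measure of the separating geodesics, however the curvature varies \cite{MC}. We ask whether there are other examples, and how much distortion curvature forces when there is no isometric embedding.

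The usual tests do not decide these questions. A Lipschitz map into $L^1$ need not be differentiable anywhere, so it has no Gauss equation. Subsets of $L^1$ satisfy the quadratic inequalities of negative type, but so does complex hyperbolic space \cite{FH}, which does not embed.

Our main result gives the order of the distortion of small balls. In dimension at least three, the excess distortion at radius $r$ is comparable to $\omega^2r^4$, where $\omega$ is the oscillation of sectional curvature at the center. Curvature changes distances by a relative amount of order $r^2$. We show that $L^1$ absorbs this change completely to first order, and that at second order it absorbs only constant curvature. As a consequence, the classical list of complete examples is exhaustive. To our knowledge, neither the classification nor either side of the estimate was known.

The closest earlier results concern topology or particular spaces. A closed manifold of negative type and dimension at least two is simply connected \cite{HKM}. The rank one symmetric spaces of negative type were determined in \cite{FH}. Complex hyperbolic space has no convex walls, which rules it out; see \cite{CDH,CD}. Our results assume no symmetry and are quantitative.

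Two ideas in the lower bound are borrowed. That almost isometric embeddings are built from almost convex cuts is the monotonicity method of \cite{CK,LR}, quantified for the Heisenberg group in \cite{CKN}. That an abundance of totally geodesic hypersurfaces forces constant curvature is Cartan's axiom of planes \cite{Ca}. We add a four point argument that gives the sharp cost of a cut, even when the cut is only known to approach a half-space at an unspecified rate. The Hilbert space embedding induced by the distance kernel \cite{Sch,SSGF} then shows that costly cuts have positive mass.

The Finsler extension is a converse to known work on Hilbert's fourth problem. Among smooth metrics whose geodesics are straight lines, those that embed in $L^1$ are characterized by their tangent norms \cite{Po,Al}. We prove that in dimension at least three, straightness is itself forced by the embedding.

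Section~\ref{sec:problem} states the problem. Section~\ref{sec:framework} collects facts about cuts and midpoints. Section~\ref{sec:method} constructs the embedding, and Section~\ref{sec:theory} proves that its distortion has the optimal order. Section~\ref{sec:application} classifies complete manifolds. Appendix~\ref{sec:finsler} treats Finsler metrics, and the other appendices contain the longer proofs.

\section{Problem: Geodesic distance in $L^1$}\label{sec:problem}

\subsection{Goal: Distortion of small balls}

Throughout, $(M,g)$ is a smooth, connected Riemannian manifold without boundary, with dimension $n$ and distance $d$. We write $L^1$ for the space of integrable functions on an arbitrary measure space.

\begin{definition}[Distortion and curvature oscillation]
\begin{enumerate}
\item The distortion $\Dist(A)$ of a set $A\subset M$ is the infimum of those $D\geq1$ for which some $f:A\to L^1$ satisfies $d(x,y)/D\leq\|f(x)-f(y)\|_1\leq d(x,y)$ for all $x,y\in A$.
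\item The curvature oscillation at $p$ is $\omega(p)=\max K-\min K$, where $K$ ranges over the sectional curvatures of the planes in $T_pM$.
\end{enumerate}
\end{definition}

We fix $p$, identify $T_pM$ with $\R^n$, and write $\omega=\omega(p)$. The curvature tensor at $p$ is $R$, with the sign for which $\ip{R(X,Y)Y}{X}$ is the sectional curvature of an orthonormal pair. The ball of radius $r$ about $p$ is $B(p,r)$, and the open unit ball of $\R^n$ is $B$. Lebesgue measure is $|\cdot|$, and $H_{u,t}=\{x:\ip xu<t\}$ for $u\in\Sp$. Positive constants $c_n,C_n$ depend only on $n$ and may change between lines. Constants in $O(\cdot)$ may depend on $(M,g,p)$.

\subsection{Previous work: Crofton formulas}

Let $g^\kappa$ be the metric of constant curvature $\kappa$ near the origin of $\R^n$, in the coordinates of central projection. Its geodesics are straight lines. Put
$$
a_n=\Big(\int_{\Sp}|u_1|\,du\Big)^{-1},\qquad F_\kappa(t)=a_n\int_0^t(1+\kappa s^2)^{-(n+1)/2}\,ds.
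$$

\begin{lemma}[Crofton formulas; \cite{Sa,Ro,MC}]\label{lem:crofton}
\begin{enumerate}
\item Near the origin, the distance of $g^\kappa$ is
$$d^\kappa(x,y)=\int_{\Sp}|F_\kappa(\ip xu)-F_\kappa(\ip yu)|\,du.$$
For $\kappa=0$ this holds on all of $\R^n$.
\item Euclidean spaces, round spheres, real hyperbolic spaces, and complete, simply connected surfaces without conjugate points embed isometrically in $L^1$.
\end{enumerate}
\end{lemma}

We also use two classical consequences of the Funk--Hecke formula.

\begin{lemma}[Spherical transforms; Chapter 3 of \cite{Gro}]\label{lem:transform}
\begin{enumerate}
\item The transform $T\psi(v)=\int_{\Sp}\sgn\ip vu\,\psi(u)\,du$ multiplies the spherical harmonics of each odd degree by a nonzero constant. Hence it is injective on odd functions, and bijective on odd polynomials of bounded degree on $\Sp$.
\item The cosine transform $\rho\mapsto\int_{\Sp}|\ip vu|\,\rho(u)\,du$ is injective on even signed measures, and it is an isomorphism of the space of smooth even functions.
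\end{enumerate}
\end{lemma}

\section{Framework: Cuts and midpoints}\label{sec:framework}

\subsection{Cuts and the distance kernel}

The next lemma is standard \cite{DL,Sch}. Its last part says that the distance, used as a kernel, determines every quadratic statistic of the cuts.

\begin{lemma}[Cut representation]\label{lem:cuts}
Let $U\subset\R^n$ be bounded and open, and let $f:U\to L^1$ be Lipschitz. Write $d_f(x,y)=\|f(x)-f(y)\|_1$. There is a jointly measurable family of sets $E\subset U$, indexed by a $\sigma$-finite measure space with measure $\mu$, with the following properties.
\begin{enumerate}
\item For all $x,y$, we have $d_f(x,y)=\int|\one_E(x)-\one_E(y)|\,d\mu$.
\item For all $x,y,z$,
$$2\mu\{E:\one_E(x)=\one_E(y)\neq\one_E(z)\}=d_f(x,z)+d_f(z,y)-d_f(x,y).$$
\item If $\varphi$ is bounded and $\int_U\varphi=0$, then
$$\int\Big(\int_E\varphi\Big)^2d\mu=-\frac12\iint\varphi(x)\varphi(y)\,d_f(x,y)\,dx\,dy.$$
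\end{enumerate}
\end{lemma}

\begin{proof}
The range of $f$ is separable, so we may take the underlying measure $ds$ to be $\sigma$-finite. Approximate $f$ uniformly within $2^{-k}$ by Borel step functions and take the pointwise upper limit. This gives representatives $f(x)(s)$, for every $x$, that are jointly measurable. Put $E_{s,t}=\{x:f(x)(s)>t\}$ and $d\mu=ds\,dt$. Integration in $t$ gives part 1. Parts 2 and 3 hold for a single cut, because $|\one_E(x)-\one_E(y)|=\one_E(x)+\one_E(y)-2\one_E(x)\one_E(y)$. Now integrate over cuts.
\end{proof}

\subsection{Curvature through iterated midpoints}

Take normal coordinates at $p$ and dilate by $1/r$. Then $B(p,r)$ becomes $B$, with metric coefficients $g_{ij}(rx)$ and distance $d_r$. For small $r$ this ball is geodesically convex, $d_r(x,y)\leq2|x-y|$, and $d_r(x,y)\to|x-y|$ uniformly as $r\to0$.

Let $m_r(x,y)$ be the geodesic midpoint. By the implicit function theorem, it is smooth in $(r,x,y)$ near $\{0\}\times\bar B\times\bar B$, with $m_0(x,y)=(x+y)/2$. In particular, for small $r$, the map $m_r(x,\cdot)$ is injective and its Jacobian is at least $c_n$. Define
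$$
Q_r(x_1,x_2,x_3,x_4)=m_r\big(m_r(x_1,x_2),m_r(x_3,x_4)\big).
$$
In flat space, $Q_r$ is the average of its arguments. In general, the way they are paired matters.

\begin{lemma}[Four point identity]\label{lem:four}
Write four points of $B$, in the unique possible way, as
$$
x_1=o+X+Y+Z,\quad x_2=o-X+Y-Z,\quad x_3=o+X-Y-Z,\quad x_4=o-X-Y+Z.
$$
Then, with a remainder that is uniform in $C^1$,
$$
Q_r(x_1,x_2,x_3,x_4)-Q_r(x_1,x_3,x_2,x_4)=-r^2R(X,Y)Z+O(r^3).
$$
\end{lemma}

\begin{proof}
The geodesic equation is $\gamma''=-\frac23r^2R(\gamma,\gamma')\gamma'+O(r^3)$. Along the segment $s+tv$, $-1\leq t\leq1$, the vector $R(s+tv,v)v=R(s,v)v$ is constant. Solving with fixed endpoints,
$$
m_r(s+v,s-v)=s+\tfrac13r^2R(s,v)v+O(r^3).
$$
Apply this with $(s,v)=(o+Y,X+Z)$, with $(s,v)=(o-Y,X-Z)$, and then to the two resulting points. Up to $O(r^3)$, the point $Q_r(x_1,x_2,x_3,x_4)$ equals
$$
o+\tfrac13r^2\{R(o,X)X+R(o,Y)Y+R(o,Z)Z+R(Y,X)Z+R(Y,Z)X\}.
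$$
Exchanging $x_2$ and $x_3$ exchanges $X$ and $Y$. The two braces differ by $-2R(X,Y)Z+R(Y,Z)X+R(Z,X)Y$, which is $-3R(X,Y)Z$ by the first Bianchi identity.
\end{proof}

\begin{definition}[Broken pairs]
A measurable set $E\subset B$ breaks the pair $(x,y)$ if $\one_E(x)=\one_E(y)\neq\one_E(m_r(x,y))$. Let $N_r(E)$ be the Lebesgue measure of the set of broken pairs in $B\times B$.
\end{definition}

If $(1-\eta)d_r\leq d_f\leq d_r$, then part 2 of Lemma~\ref{lem:cuts} shows that the cuts breaking a given pair have mass at most $\eta\,d_r(x,y)/2\leq\eta$. Therefore
\begin{equation}\label{eq:budget}
\int N_r(E)\,d\mu\leq\eta\,|B|^2.
\end{equation}

\section{Method: Bending the Crofton embedding}\label{sec:method}

We start from the Crofton embedding of a space of constant curvature and bend its hyperplanes. The first variation of the $L^1$ norm is the transform $T$ of Lemma~\ref{lem:transform}. Since $T$ is invertible, the bending can match any small change of the metric.

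\begin{construction}[Embedding of a small ball]\label{con:embedding}
Let $\kappa$ be one of the sectional curvatures at $p$. Use the coordinates $x\mapsto\exp_p(\vartheta(|x|)x/|x|)$, where $\vartheta(t)=\int_0^t(1+\kappa s^2)^{-1}ds$. In constant curvature $\kappa$, these are the coordinates of central projection.
\begin{enumerate}
\item For $v\in\Sp$, let $L(x,v)$ be the Taylor polynomial of degree four in $x$, at $x=0$, of $|v|_{g(x)}-|v|_{g^\kappa(x)}$. It is an even polynomial in $v$.
\item Put $\Psi(x,v)=\int_0^{\ip xv}L(x-sv,v)\,ds$. It is a polynomial, and it is odd in $v$.
\item Put $\psi(x,\cdot)=T^{-1}\Psi(x,\cdot)$, and define $f(x)\in L^1(\Sp)$ by
$$f(x)(u)=F_\kappa(\ip xu)+\psi(x,u).$$
\end{enumerate}
\end{construction}

\begin{proposition}[Upper bound]\label{prop:upper}
Let $n\geq2$. For distinct $x,y\in B(p,r)$, the map of Construction~\ref{con:embedding} satisfies
$$
\left|\frac{\|f(x)-f(y)\|_1}{d(x,y)}-1\right|\leq C_n\omega^2r^4+O(r^5).
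$$
\end{proposition}

Appendix~\ref{sec:upper} gives the proof. The exponent arises as follows. The bending has slope of order $\omega r^2$, and the first variation formula is exact except on a set of directions whose measure is also of order $\omega r^2$.

\section{Theory: The optimal order of distortion}\label{sec:theory}

\begin{theorem}[Distortion of small balls]\label{thm:main}
Let $n\geq3$. For every $p\in M$,
$$
c_n\,\omega(p)^2\leq\liminf_{r\to0}\frac{\Dist(B(p,r))-1}{r^4}\leq\limsup_{r\to0}\frac{\Dist(B(p,r))-1}{r^4}\leq C_n\,\omega(p)^2.
$$
\end{theorem}

The upper bound is Proposition~\ref{prop:upper}. For the lower bound, define
$$
\beta(u)=\max\{|\ip{R(X,Y)Z}{u}|:\ X,Y,Z\in u^\perp,\ |X|,|Y|,|Z|\leq1\},\qquad u\in\Sp.
$$
By the Codazzi equation, $\beta(u)=0$ if $u$ is normal to a totally geodesic hypersurface through $p$. The next lemma is a quantitative version for arbitrary measurable sets.

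\begin{lemma}[Cost of a cut]\label{lem:cost}
Suppose that $r_j\to0$ and that $\one_{E_j}\to\one_{H_{u,t}}$ in $L^1(B)$, where $|t|\leq1/4$. Then
$$\liminf_{j\to\infty} r_j^{-4}N_{r_j}(E_j)\geq c_n\beta(u)^2.$$
\end{lemma}

Appendix~\ref{sec:lower} gives the proof. We choose four points just inside $E_j$ and move each of them outside by a step of order $r_j^2$. By Lemma~\ref{lem:four}, the steps can be chosen so that the inner points and the outer points have a common iterated midpoint. One of the six pairs involved must then be broken.

It remains to show that every almost isometric embedding uses directions with $\beta(u)>0$. A single test function detects them. Fix a nonzero smooth radial function $\theta\geq0$ supported in $\{|x|\leq1/4\}$. Let $\tilde\theta(t)$ be its integral over the hyperplane $\{x_1=t\}$.

\begin{lemma}[Test function]\label{lem:test}
Let $n\geq3$. There is a homogeneous quartic polynomial $P$ with $|P|\leq\beta$ on $\Sp$ and $\int_{\Sp}P^2\geq c_n\omega^2$. The function $\varphi=P(\nabla)\theta$ has integral zero, and
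\begin{equation}\label{eq:test}
\int_{H_{u,t}}\varphi=P(u)\,\tilde\theta'''(t),\qquad-\frac12\iint\varphi(x)\varphi(y)|x-y|\,dx\,dy\geq c_n\omega^2.
\end{equation}
\end{lemma}

\begin{proof}
Let $b$ be the maximum of $|\ip{R(Y,X)X}{u}|$ over orthonormal triples, attained at $(X_0,Y_0,u_0)$. For a unit vector $X$, the eigenvalues of the symmetric operator $R(\cdot,X)X$ on $X^\perp$ differ by at most $2b$. Thus the curvatures of two planes with a common line differ by at most $2b$. Given any two planes, some third plane shares a line with each. Hence $\omega\leq4b$.

Put $Au=\ip u{u_0}X_0-\ip u{X_0}u_0$ and $A'u=\ip u{u_0}Y_0-\ip u{Y_0}u_0$. Both vectors are orthogonal to $u$ and have length at most $|u|$. So $P(u)=\ip{R(A'u,Au)Au}{u}$ satisfies $|P|\leq\beta$ on $\Sp$, and $|P(u_0)|=b$. Equivalence of norms on quartics gives $\int P^2\geq c_n\omega^2$.

The integral of $\varphi$ over $\{\ip xu=t\}$ is $P(u)\tilde\theta^{(4)}(t)$, which gives the identity in~\eqref{eq:test}. By Lemma~\ref{lem:crofton}, half-spaces with the measure $a_n\,du\,dt$ are a cut representation of $|x-y|$. Part 3 of Lemma~\ref{lem:cuts} then shows that the double integral in~\eqref{eq:test}, with its factor $-\frac12$, equals $a_n\int P^2\int(\tilde\theta''')^2$.
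\end{proof}

To obtain compactness, we use the fractional perimeter
$$
S(E)=\iint_{B\times B}\frac{|\one_E(x)-\one_E(y)|}{|x-y|^{n+1/2}}\,dx\,dy.
$$
A family of sets with bounded $S$ is precompact in $L^1(B)$ \cite[Theorem 7.1]{DPV}.

\begin{proposition}[An inequality for all cuts]\label{prop:ineq}
For every $\delta>0$, there is $r_0>0$ such that for all $0<r<r_0$ and all measurable $E\subset B$,
$$
\Big(\int_E\varphi\Big)^2\leq C_n\,r^{-4}N_r(E)+\delta\,S(E).
$$
\end{proposition}

\begin{proof}
Take $C_n=2\|\tilde\theta'''\|_\infty^2/c_n$, with $c_n$ from Lemma~\ref{lem:cost}. Suppose the inequality fails for $E_j$ and $r_j\to0$. The left side is bounded, so $S(E_j)$ is bounded and $N_{r_j}(E_j)\to0$. After passing to a subsequence, $\one_{E_j}\to\one_E$ in $L^1(B)$.

Since $\int\varphi=0$, there is a constant $C$ with
$$\Big|\int_{E_j}\varphi\Big|\leq\|\varphi\|_\infty\min(|E_j|,|B\setminus E_j|)\leq C\,S(E_j).$$
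Failure of the inequality therefore forces $|\int_{E_j}\varphi|>\delta/C$. Hence $\int_E\varphi\neq0$, and both $E$ and $B\setminus E$ have positive measure.

The maps $m_{r_j}$ converge uniformly to $m_0$, and they push Lebesgue measure on $B\times B$ forward to measures with uniformly bounded densities. Approximating $\one_E$ by continuous functions, we get $\one_{E_j}\circ m_{r_j}\to\one_E\circ m_0$ in $L^1(B\times B)$. Thus $N_0(E)=0$. By Lemma~\ref{lem:unbroken} in Appendix~\ref{sec:lower}, $E$ agrees almost everywhere with some $H_{u,t}\cap B$. By~\eqref{eq:test}, $|t|\leq1/4$. Now the assumed failure, Lemma~\ref{lem:cost}, and~\eqref{eq:test} give
$$
\Big(\int_E\varphi\Big)^2\geq2\|\tilde\theta'''\|_\infty^2\,\beta(u)^2\geq2\Big(\int_E\varphi\Big)^2,
$$
a contradiction.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}]
For each small $r$, choose $f:B\to L^1$ with $(1-\eta_r)d_r\leq d_f\leq d_r$, where $\eta_r=\Dist(B(p,r))-1+r^5$. By the upper bound, $\eta_r\to0$. Hence $d_f(x,y)\to|x-y|$ uniformly.

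Integrate Proposition~\ref{prop:ineq} over the cuts of $f$. By part 3 of Lemma~\ref{lem:cuts} and~\eqref{eq:test}, the left side has a limit of at least $c_n\omega^2$. The first term on the right is at most $C_nr^{-4}\eta_r$ by~\eqref{eq:budget}. For the second term,
$$\int S(E)\,d\mu\leq2\iint_{B\times B}|x-y|^{1/2-n}\,dx\,dy\leq C_n.$$
Therefore $c_n\omega^2\leq C_n\liminf_{r\to0}r^{-4}\eta_r+C_n\delta$. Let $\delta\to0$.
\end{proof}

\begin{corollary}[Local rigidity]\label{cor:local}
Let $n\geq3$. Every point of $M$ has a neighborhood that embeds isometrically in $L^1$ if and only if $M$ has constant sectional curvature.
\end{corollary}

\begin{proof}
Local embeddings force $\omega\equiv0$ by Theorem~\ref{thm:main}, and Schur's theorem then gives constant curvature. The converse is Lemma~\ref{lem:crofton}.
\end{proof}

\section{Application: Classification of complete manifolds}\label{sec:application}

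\begin{theorem}[Complete manifolds in $L^1$]\label{thm:global}
A complete, connected Riemannian manifold of positive dimension embeds isometrically in $L^1$ if and only if, up to scale, it is one of the following:
\begin{enumerate}
\item a Euclidean space;
\item a round sphere, including the circle;
\item a real hyperbolic space;
\item a simply connected surface without conjugate points.
\end{enumerate}
\end{theorem}

Appendix~\ref{sec:global} gives the proof. In dimension at least three, Corollary~\ref{cor:local} leaves only the quotients of the model spaces to be excluded. For surfaces, the obstruction comes from the cut locus.

\begin{remark}[Products and symmetric spaces]
The manifolds $\mathbb S^2\times\R$ and $\mathbb H^2\times\R$ have $\omega>0$, although their factors embed. So do the complex projective and complex hyperbolic planes, and the positive definite matrices of size at least two with the affine invariant metric. In each case no nonempty open subset embeds isometrically, and balls have distortion $1+\Theta(r^4)$.
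\end{remark}

\begin{remark}[Random partitions]
Theorem~\ref{thm:global} also lists the complete manifolds that carry, for every $\lambda>0$, a random partition in which $x$ and $y$ share a cell with probability $e^{-\lambda d(x,y)}$. Given a cut representation, use a Poisson process of cuts with intensity $\lambda\mu$. Conversely, coloring the cells by fair coins embeds $(1-e^{-\lambda d})/\lambda$ in $L^1$ on each finite set. Let $\lambda\to0$, and use that $L^1$ embeddability is closed under pointwise limits and determined by finite subsets \cite{DL}.
\end{remark}

\section{Discussion}

In dimension at least three, $L^1$ accommodates constant curvature and no other kind, and the cost of any other curvature is quadratic in its oscillation. The constants in Theorem~\ref{thm:main} are not optimized, and we have not shown that the limit exists. Our lower bound uses cuts in an essential way, so it does not determine which manifolds satisfy the weaker hypermetric inequalities \cite{DL}. For Finsler metrics, our characterization is local, and we do not classify the complete examples.

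\appendix

\section{Extension: Finsler metrics}\label{sec:finsler}

A Finsler metric $F(x,v)$ is assumed to be reversible, smooth for $v\neq0$, and strongly convex, meaning that $F^2$ has a positive definite Hessian in $v$. It is locally projectively flat if every point has a chart in which geodesics are straight lines. Such metrics are the subject of Hilbert's fourth problem.

\begin{theorem}[Finsler metrics in $L^1$]\label{thm:finsler}
For a Finsler manifold of dimension $n\geq3$, the following are equivalent.
\begin{enumerate}
\item Every point has a neighborhood that embeds isometrically in $L^1$.
\item The metric is locally projectively flat, and every tangent normed space embeds isometrically in $L^1$.
\end{enumerate}
\end{theorem}

In a chart, Lemma~\ref{lem:transform} gives a unique smooth function $\rho(x,u)$, even in $u$, with
\begin{equation}\label{eq:cosine}
F(x,v)=\int_{\Sp}|\ip vu|\,\rho(x,u)\,du.
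\end{equation}
A finite dimensional norm embeds in $L^1$ exactly when it is the cosine transform of a positive measure \cite{DL}. For $F(x,\cdot)$, this means $\rho(x,\cdot)\geq0$.

Write the geodesic equation as $\gamma''+2G(\gamma,\gamma')=0$, where $G$ is homogeneous of degree two in $v$. The Berwald tensor is $\mathcal B=\partial_v^3G$, and the Jacobi operator is the tensor
$$
\mathcal R^i_k=2\partial_{x^k}G^i-v^j\partial_{x^j}\partial_{v^k}G^i+2G^j\partial_{v^j}\partial_{v^k}G^i-\partial_{v^j}G^i\,\partial_{v^k}G^j,
$$
which satisfies $\mathcal Rv=0$. The Douglas tensor is $\mathcal D=\partial_v^3\{G-(n+1)^{-1}(\dv_vG)\,v\}$.

\begin{lemma}[Douglas' theorem; \cite{Do} and Chapter 13 of \cite{Sh}]\label{lem:douglas}
Let $n\geq3$. Suppose that $\mathcal D=0$, and that for every $v\neq0$ the operator $\mathcal R$ induces a scalar operator on $T_xM/\R v$, i.e.\ the Weyl tensor vanishes. Then the metric is locally projectively flat.
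\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:finsler}]
That 2 implies 1 is due to \cite{Po,Al}, and we recall the argument. In a chart with straight geodesics, Hamel's equations say that $\partial_{x^i}\partial_{v^j}F$ is symmetric in $i,j$. By~\eqref{eq:cosine}, this reads $T(u_j\partial_{x^i}\rho-u_i\partial_{x^j}\rho)=0$. Hence $\nabla_x\rho$ is parallel to $u$, and on a small ball $\rho(x,u)=h(u,\ip xu)$ with $h\geq0$. For $f(x)(u)=\int_0^{\ip xu}h(u,s)\,ds$, the norm $\|f(x)-f(y)\|_1$ is the length of the segment $[x,y]$, which is $d(x,y)$.

Now suppose 1. Work in a small neighborhood $U$ that is simple in the sense of Appendix~\ref{sec:lower}, and apply Lemma~\ref{lem:cuts} to the embedding.

\emph{Step 1: Totally geodesic hypersurfaces.} By part 2 of Lemma~\ref{lem:cuts}, almost every cut breaks almost no pair. By Lemma~\ref{lem:unbroken}, up to a null set it is either trivial or one side of a smooth, totally geodesic hypersurface $\Sigma_E$. Let $\nu$ and $dA$ be the Euclidean unit normal and area element. For $0\leq\chi\in C_c(U)$ and $v\in\R^n$,
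$$
\lim_{t\downarrow0}\frac1t\int\chi(x)\,|\one_E(x+tv)-\one_E(x)|\,dx=\int_{\Sigma_E}\chi\,|\ip v\nu|\,dA.
$$
Apply Fatou's lemma, with $v$ ranging over a basis. It shows that the area of $\Sigma_E$ in any compact set is $\mu$-integrable. A constant multiple of such an area dominates the quotients above. Integrating over cuts, we obtain
$$
\int\chi(x)F(x,v)\,dx=\int\!\!\int_{\Sigma_E}\chi\,|\ip v\nu|\,dA\,d\mu.
$$
By~\eqref{eq:cosine} and injectivity of the cosine transform, $\rho\,dx\,du$ is the image of $dA\,d\mu$ under $(x,\nu)$, symmetrized in $\nu$. Hence $\rho\geq0$, so the tangent norms embed. Moreover, for a dense set of pairs $(x,u)$ in the open set $\{\rho>0\}$, some totally geodesic hypersurface passes through $x$ with normal $u$.

\emph{Step 2: Pointwise identities.} In coordinates where such a hypersurface is $\{x^n=0\}$, the function $G^n$ vanishes whenever $x^n=v^n=0$. At those points, the formulas above give $\mathcal B^n_{abc}=0$ and $\mathcal R^n_a=0$ for $a,b,c<n$. Since both are tensors, in the original chart
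\begin{equation}\label{eq:tangent}
\ip{\mathcal B_{(x,v)}(w,w,w)}{u}=0,\qquad\ip{\mathcal R_{(x,v)}w}{u}=0\qquad\text{for }v,w\in u^\perp,\ v\neq0.
\end{equation}
By continuity, \eqref{eq:tangent} holds whenever $\rho(x,u)>0$.

Fix $x$ and a unit vector $v$. The Hessian of $F(x,\cdot)$ at $v$ is $2\int_{\Sp\cap v^\perp}(u\otimes u)\rho(x,u)\,du$, and it is nonzero by strong convexity. So~\eqref{eq:tangent} holds for $u$ in a nonempty open cone of $v^\perp$. After substituting $w=|u|^2y-\ip uyu$, the identities are polynomial in $u$ for each $y$. They therefore hold for all $u\in v^\perp$. In other words, $\mathcal B(w,w,w)$ and $\mathcal Rw$ lie in the span of $v$ and $w$, for every $w$. In particular, $\mathcal R$ is scalar on $T_xM/\R v$.

\emph{Step 3: The Douglas tensor.} By the product rule, $\mathcal D(w,w,w)$ also lies in the span of $v$ and $w$. By homogeneity, $\mathcal D(v,\cdot,\cdot)=0$. Thus $\mathcal D$ induces a cubic polynomial map on $T_xM/\R v$ whose value at $w$ is parallel to $w$. This quotient has dimension at least two, so the map is $q(w)w$ for a quadratic form $q$. The trace of $\mathcal D(\cdot,w,w)$ is then $(n+1)q(w)/3$. This trace is zero, because $G-(n+1)^{-1}(\dv_vG)v$ has zero divergence in $v$. Hence $q=0$, and $\mathcal D=\tau\,v$ for a symmetric trilinear form $\tau$ that depends smoothly on $v$.

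The derivative $\partial_v\mathcal D$ is symmetric in all four arguments. Pairing it with $u\perp v$ gives
$$\ip uy\,\tau(w,\cdot,\cdot)=\ip uw\,\tau(y,\cdot,\cdot).$$
Given $w$, choose a unit vector $u$ orthogonal to $v$ and $w$, which is possible because $n\geq3$. Taking $y=u$ gives $\tau=0$. So $\mathcal D=0$, and Lemma~\ref{lem:douglas} applies.
\end{proof}

\section{Upper bound proof}\label{sec:upper}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
By polarization, $R$ differs from the tensor of constant curvature $\kappa$ by at most $C_n\omega$. Our coordinates differ from normal coordinates by the same map $x+O(|x|^3)$ for both $g$ and $g^\kappa$. Hence $g-g^\kappa$ vanishes to first order at the origin, and its quadratic Taylor coefficients are at most $C_n\omega$. The ball $B(p,r)$ is a Euclidean ball of radius $r+O(r^3)$. Take $x=y+\ell v$ with $x,y$ in this ball, $\ell>0$, and $|v|=1$. Let $\Lambda$ be the $g$-length of the segment $[y,x]$.

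\emph{Step 1: Segments almost minimize.} The segment is a geodesic of $g^\kappa$. Comparing Christoffel symbols, its geodesic curvature for $g$ is at most $k=C_n\omega r+O(r^2)$. Let $\gamma(s)$ be its parametrization by $g$-arc length, and let $\alpha(s)$ be the angle between $\gamma'$ and the gradient of $d(y,\cdot)$. For small $r$, the Hessian of $d(y,\cdot)$ is nonnegative on the ball. Hence $(\cos\alpha)'\geq-k\sin\alpha$. Since $\alpha(0+)=0$, it follows that $\alpha(s)\leq ks$. Therefore
\begin{equation}\label{eq:chord}
\Lambda\geq d(x,y)=\int_0^\Lambda\cos\alpha\,ds\geq\Lambda\big(1-k^2\Lambda^2/6\big)\geq\Lambda\big(1-C_n\omega^2r^4-O(r^5)\big).
\end{equation}

\emph{Step 2: The embedding computes the length of segments.} As a polynomial in $x$, $\psi$ has terms of degrees three, four, and five. Its cubic coefficients are at most $C_n\omega$. Hence $|\nabla_x\psi|\leq\varepsilon$ on the ball, where $\varepsilon=C_n\omega r^2+O(r^3)$. Write $f(x)-f(y)=a+b$, with
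$$
a(u)=F_\kappa(\ip xu)-F_\kappa(\ip yu),\qquad b(u)=\psi(x,u)-\psi(y,u).
$$
Then $\sgn a=\sgn\ip vu$, $|a|\geq c_n\ell|\ip vu|$, and $|b|\leq\varepsilon\ell$. Pointwise,
$$
0\leq|a+b|-|a|-(\sgn a)\,b\leq2|b|\,\one\{|a|\leq|b|\}.
$$
The set $\{|a|\leq|b|\}$ has measure at most $C_n\varepsilon$, so the right side integrates to at most $C_n\varepsilon^2\ell$. By Lemma~\ref{lem:crofton}, $\int|a|=d^\kappa(x,y)$. By construction,
$$
\int(\sgn a)\,b=\Psi(x,v)-\Psi(y,v)=\int_0^\ell L(y+sv,v)\,ds=\Lambda-d^\kappa(x,y)+O(r^5\ell).
$$
Hence $\|f(x)-f(y)\|_1$ differs from $\Lambda$ by at most $\{C_n\omega^2r^4+O(r^5)\}\ell$. Combine this with~\eqref{eq:chord} and $\ell\leq2\Lambda$.
\end{proof}

\section{Lower bound lemmas}\label{sec:lower}

\subsection{Sets that break no pairs}

We state this lemma for Finsler metrics, so that it also serves Appendix~\ref{sec:finsler}. Call an open set $U$ in a chart simple if two conditions hold. First, any two of its points are joined by a unique geodesic within $U$, and this geodesic is minimizing. Second, $(x,v)\mapsto(x,\exp_xv)$ maps the initial velocities of these geodesics onto $U\times U$ by a $C^1$ diffeomorphism that is smooth for $v\neq0$. Every point has arbitrarily small simple neighborhoods \cite{Wh}, and the Euclidean ball is simple. Below, $m$ is the midpoint map of $U$, and convexity refers to these geodesics.

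\begin{lemma}[Unbroken sets]\label{lem:unbroken}
Let $U$ be simple. Suppose that $E\subset U$ breaks almost no pair, and that $E$ and $U\setminus E$ have positive measure. Then, up to a null set, $E$ is one side of a smooth, totally geodesic hypersurface that is closed in $U$. In the Euclidean ball, this hypersurface is a hyperplane.
\end{lemma}

\begin{proof}
Define the reflection $s_z$ by $m(x,s_z(x))=z$, on the open set of $x$ where a solution exists in $U$. It is a $C^1$ diffeomorphism that depends continuously on $z$, in $C^1$ on compact sets. Hence $\Gamma(z)=|\{x\in E:s_z(x)\in E\}|$ is lower semicontinuous, and $V=\{\Gamma>0\}$ is open. By the hypothesis and the change of variables $(x,y)\mapsto(x,m(x,y))$, we have $\Gamma=0$ almost everywhere outside $E$. So every point of $V$ is a density point of $E$.

Conversely, if $x$ and $y$ are density points of $E$, possibly equal, then $\Gamma(m(x,y))>0$. Thus $V$ is the set of density points of $E$. It is open and closed under midpoints, hence convex. In the same way, the density points of $U\setminus E$ form an open convex set $V'$. These two sets are disjoint and their union has full measure. A point outside $\bar V'$ lies in $V$, and a point outside $\bar V$ lies in $V'$. So $\Sigma=U\setminus(V\cup V')$ equals $\bar V\cap\bar V'$, with closures taken in $U$. It is nonempty because $U$ is connected.

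Fix $x\in\Sigma$, and suppose that a geodesic from $x$ passes through $y\in V$. Each point between $x$ and $y$ lies on a geodesic from a point of $V$ near $x$ to a point near $y$, so it belongs to $V$. No point beyond $y$ belongs to $\bar V'$, because $\bar V'$ is convex and contains $x$ but not $y$. Hence $V$ and $V'$ correspond under $\exp_x$ to disjoint, nonempty open cones with dense union. Their closures are convex, because
$$t^{-1}\exp_x^{-1}m(\exp_xta,\exp_xtb)\to(a+b)/2\qquad\text{as }t\downarrow0.$$
The closures are therefore complementary half-spaces, and $\Sigma$ is the image of a hyperplane under $\exp_x$. In particular, $\Sigma$ is smooth away from $x$. Since $x\in\Sigma$ was arbitrary, $\Sigma$ is smooth everywhere and totally geodesic.
\end{proof}

\subsection{The cost of a cut}

\begin{proof}[Proof of Lemma~\ref{lem:cost}]
Assume $\beta=\beta(u)>0$. Abbreviate $r=r_j$, $E=E_j$, $m=m_r$, and $H=H_{u,t}$. All statements are for large $j$, and remainders may depend on $u$ and $t$.

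\emph{Step 1: A region of quadruples.} In the notation of Lemma~\ref{lem:four}, put $w(x_1,\ldots,x_4)=-R(X,Y)Z$. Choose a reference quadruple with $o=tu$ and with $X,Y,Z\in u^\perp$ of length $1/8$, such that $\ip wu=\lambda$, where $\lambda=\beta/512$. Its four points lie in $\partial H$ and have norm at most $5/8$.

If each point moves within $\partial H$ by at most $1/400$, then $X,Y,Z$ move within $u^\perp$ by at most $1/400$. By trilinearity, $\ip wu$ remains at least $(2-1.02^3)\lambda>7\lambda/8$. Intersect the balls of radius $1/400$ about the reference points with a thin slab about $\partial H$. This gives convex open sets $U_1,\ldots,U_4$ on whose product $\ip wu\geq7\lambda/8$. Fix smooth functions $0\leq\chi_i\leq1$, compactly supported in $U_i$, with $\int_{\partial H}\chi_i\geq c_n$.

\emph{Step 2: A second quadruple with the same iterated midpoint.} Put $x_i'=x_i+r^2\lambda u$ for $i=2,3,4$. Define $x_1'$ by
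\begin{equation}\label{eq:same}
Q_r(x_1',x_3',x_2',x_4')=Q_r(x_1,x_2,x_3,x_4).
\end{equation}
At $r=0$, the derivative of the left side in $x_1'$ is $I/4$. By the implicit function theorem and Lemma~\ref{lem:four}, there is a smooth solution, and uniformly in $C^1$,
$$
x_1'=x_1+r^2h_1+O(r^3),\qquad h_1=4w-3\lambda u.
$$
Put $h_i=\lambda u$ for $i=2,3,4$. Then $\ip{h_i}u\geq\lambda/2$ for all four indices.

\emph{Step 3: Many points cross the boundary of $E$.} Let $\Phi_i$ be the map $x_i\mapsto x_i'$, with the other three points fixed. It is a diffeomorphism of $U_i$ onto its image. Define
$$A_i=\{x\in U_i\cap E:\Phi_i(x)\notin E\}.$$
Only $A_1$ depends on the other points. By a change of variables and the divergence theorem,
\begin{align*}
|A_i|&\geq\int\chi_i\,(\one_E-\one_E\circ\Phi_i)=\int_E\big\{\chi_i-(\chi_i\circ\Phi_i^{-1})\det D\Phi_i^{-1}\big\}\\
&=r^2\int_E\dv(\chi_ih_i)+O(r^3)=r^2\Big\{\int_{\partial H}\chi_i\ip{h_i}u+o(1)\Big\}.
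\end{align*}
The last step uses only $\one_E\to\one_H$ in $L^1(B)$. It is uniform in the other points, because $\dv(\chi_ih_i)$ is uniformly bounded. Hence $|A_i|\geq\sigma$ for all $i$, where $\sigma=c_n\beta r^2$.

\emph{Step 4: Counting broken pairs.} Draw $x_2,x_3,x_4$ independently and uniformly from $A_2,A_3,A_4$. Given these, draw $x_1$ uniformly from $A_1$. All $x_i$ lie in $E$, and all $x_i'$ lie outside $E$. Consider the six pairs
\begin{gather*}
(x_1,x_2),\quad(x_3,x_4),\quad\big(m(x_1,x_2),m(x_3,x_4)\big),\\
(x_1',x_3'),\quad(x_2',x_4'),\quad\big(m(x_1',x_3'),m(x_2',x_4')\big).
\end{gather*}
If no pair in the first row is broken, the point in~\eqref{eq:same} lies in $E$. If no pair in the second row is broken, it lies outside $E$. So at least one of the six is always broken.

Each pair has a density of at most $C_n\sigma^{-2}$ on $B\times B$. For the middle pair in each row, this follows from independence. For each of the others, condition on $(x_2,x_3,x_4)$. The first entry is then the image of $x_1$ under an injective map with Jacobian at least $c_n$, so its conditional density is at most $C_n/\sigma$. The second entry is a function of $(x_2,x_3,x_4)$. Its density is at most $C_n/\sigma$ by the same reasoning, after conditioning on all but one of the variables on which it depends.

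A union bound now gives $1\leq6C_n\sigma^{-2}N_r(E)$. That is, $N_r(E)\geq c_n\beta^2r^4$.
\end{proof}

\section{Classification proof}\label{sec:global}

\subsection{Geometric facts from the literature}

\begin{lemma}[Negative type; \cite{HKM}]\label{lem:hkm}
A closed Riemannian manifold of dimension at least two whose distance has negative type is simply connected. This applies to manifolds that embed isometrically in $L^1$, since $L^1$ has negative type.
\end{lemma}

\begin{lemma}[Typical cut points; \cite{Ha} and Section 4.4 of \cite{SST}]\label{lem:hartman}
Let $x$ be a point of a complete surface. For almost every $t>0$, each cut point of $x$ at distance $t$ is joined to $x$ by exactly two minimizing geodesics, and is conjugate to $x$ along neither.
\end{lemma}

The references state Lemma~\ref{lem:hartman} for the distance from a smooth closed curve. We apply it to a small geodesic circle about $x$.

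\begin{lemma}[Blaschke surfaces; \cite{Gre} and Chapter 5 of \cite{Be}]\label{lem:green}
Suppose that at each point of a closed surface, the distance to the cut point is the same in all directions. Then the surface is a round sphere or a round projective plane.
\end{lemma}

\subsection{Main argument}

\begin{lemma}[Two geodesics force many]\label{lem:many}
Let $M$ be complete and isometrically embedded in $L^1$. Suppose that two minimizing geodesics from $y$ to $x$ have linearly independent directions at $y$. Then there are uncountably many minimizing geodesics from $y$ to $x$.
\end{lemma}

\begin{proof}
Say that $z$ is between $y$ and $x$ if $d(y,z)+d(z,x)=d(y,x)$. In $L^1$, this means that the value of $z$ lies between the values of $y$ and $x$ almost everywhere. Hence if $z$ and $z'$ are between $y$ and $x$, so is every point between $z$ and $z'$.

Take $z$ and $z'$ on the two geodesics, close to $y$. The minimizing geodesic from $z$ to $z'$ stays in a normal neighborhood of $y$ and avoids $y$. Each of its points lies on a minimizing geodesic from $y$ to $x$. The initial directions of these geodesics trace a nonconstant continuous path.
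\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
The listed spaces embed by Lemma~\ref{lem:crofton}. Conversely, suppose that $M$ embeds. If $n=1$, it is a line or a circle.

\emph{Dimension at least three.} By Corollary~\ref{cor:local}, $M$ has constant curvature. If the curvature is positive, $M$ is closed, and it is a sphere by Lemma~\ref{lem:hkm}. Otherwise $M=\tilde M/\Pi$, with $\tilde M$ Euclidean or hyperbolic, and any two points of $M$ are joined by at most countably many geodesics.

Suppose that $\Pi$ is nontrivial. Fix $\tilde x\in\tilde M$. The boundary of its Dirichlet domain separates $\tilde M$, so it is uncountable. Choose a boundary point $\tilde y$ that is not the midpoint of $\tilde x$ and any of its translates. For some $\pi\in\Pi\setminus\{1\}$, both $\tilde x$ and $\pi\tilde x$ are orbit points nearest to $\tilde y$. The directions from $\tilde y$ to these points are neither equal nor opposite. Projecting to $M$ contradicts Lemma~\ref{lem:many}. Hence $M=\tilde M$.

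\emph{Dimension two.} Fix $x$, and let $e(\phi)$ be the unit vector at $x$ with angle $\phi$. Let $c(\phi)\in(0,\infty]$ be the distance to the cut point in that direction, a continuous function of $\phi$. We claim that $c$ is constant.

If not, its range contains an interval. Let $t=c(\phi)$ be a finite value covered by Lemma~\ref{lem:hartman}, and put $y=\exp_x(te(\phi))$. Near $y$, the distance from $x$ is $\min(\varrho_1,\varrho_2)$, where $\varrho_1,\varrho_2$ are the smooth length functions of the geodesics near the two minimizers. Let $\varrho_1$ correspond to $e(\phi)$. By Lemma~\ref{lem:many}, $\nabla\varrho_2=-\nabla\varrho_1$ at $y$.

For $\phi'$ near $\phi$, the cut point in direction $\phi'$ is close to $y$ and is not conjugate to $x$. It therefore has a second minimizer, and $s=c(\phi')$ solves
$$s-\varrho_2\big(\exp_x(se(\phi'))\big)=0.$$
At $(t,\phi)$, the derivative of the left side in $s$ is $2$. Its derivative in $\phi'$ is zero, by the Gauss lemma. Hence $c'(\phi)=0$. The image of the set where a real function has derivative zero is null. Yet this image contains almost every point of an interval, which proves the claim.

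If $c=\infty$ at every $x$, then all geodesics minimize, so $M$ is simply connected and has no conjugate points. If $c$ is finite at some $x$, then $M$ is closed, and it is a round sphere by Lemmas~\ref{lem:green} and~\ref{lem:hkm}.
\end{proof}

\end{document}
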